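# Large trees of bounded degree are graceful

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colour each edge $xy$ of the complete graph on $\{0,\dots,n-1\}$ by $|x-y|$. An $n$-vertex tree is called graceful if it has a rainbow copy in this colouring. In 1967, Rosa conjectured that every tree is graceful. We prove this conjecture for (i) all sufficiently large trees of bounded maximum degree and (ii) all trees with at most $cn$ leaves, whatever their degrees, where $c>0$ is an absolute constant. In particular, every tree becomes graceful once each edge is subdivided a large enough constant number of times.

## 1. Introduction

### 1.1. Spanning rainbow trees

A subgraph of an edge-coloured graph is *rainbow* if no colour appears on it twice. A central problem is to decide which spanning trees have rainbow copies in a coloured complete graph, and it is hardest when there is no colour to spare.

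Gould, Kelly, Kühn and Osthus [5] showed that almost all optimal colourings of $K_n$ have a rainbow Hamilton path. Building on Montgomery's work [13] on transversals, Bowtell, Montgomery, Müyesser and Pokrovskiy [2] proved Andersen's conjecture for large $n$: every proper colouring of $K_n$ has a rainbow path on $n-1$ vertices. Montgomery, Pokrovskiy and Sudakov [14] found rainbow copies of all trees on $(1-o(1))n$ vertices. Müyesser and Pokrovskiy [17] treated spanning trees of bounded degree in the colourings given by abelian groups.

### 1.2. Graceful labellings

The best-known problem of this kind concerns the colouring by differences. A *graceful labelling* of an $n$-vertex tree $T$ is a bijection $f:V(T)\to\{0,\dots,n-1\}$ such that the numbers $|f(x)-f(y)|$, $xy\in E(T)$, are distinct.

**Conjecture 1.1** (Rosa [18])**.** *Every tree has a graceful labelling.*

This conjecture implies Ringel's conjecture, which is now known for large $n$ [9, 15]. Conjecture 1.1 itself is known for special families, such as caterpillars [18], trees with at most four leaves [7], trees of diameter at most five [6] and trees on at most 35 vertices [3]. It is open even for spiders, the trees with at most one vertex of degree greater than two (see [19]).

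The general results are approximate. Adamaszek, Allen, Grosu and Hladký [1] showed that $(1+o(1))n$ labels suffice when the maximum degree is $o(n/\log n)$. Letzter, Pokrovskiy and Williams [10] showed that every tree has a labelling with $(1-o(1))n$ distinct differences.

We prove the exact conjecture for large trees of bounded degree.

**Theorem 1.2.** *For every $\Delta$ there is $n_0$ such that every tree with at least $n_0$ vertices and maximum degree at most $\Delta$ is graceful.*

Trees close to a path are the most constrained, since the differences in a graceful labelling of a path have almost the largest possible sum. For such trees we need no degree condition.

**Theorem 1.3.** *There is $c>0$ such that every $n$-vertex tree with at most $cn$ leaves is graceful.*

**Corollary 1.4.** *There is $C$ such that every spider whose legs have average length at least $C$ is graceful, as is every tree obtained from a tree by subdividing each edge at least $C$ times.*

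Several ingredients come from earlier work. We use Montgomery's distributive absorption [12], with the two-sided template of [5]. Our difference switchers reverse a subpath, as the gadgets of [5] do. The reduction of a zero-sum set to pairs $\{z,-z\}$ follows Müyesser and Pokrovskiy [16], and the nested reservoirs are in the spirit of iterative absorption [4]. Placing small subtrees in opposite windows is an idea from [1].

## 2. Notation

The *labels* are $0,\dots,n-1$ and the *differences* are $1,\dots,n-1$. An edge $xy$ between labels *uses* the difference $|x-y|$. The *order* of a path is its number of vertices.

A label $z$ is *left* if $z<n/2$ and *right* otherwise. Its *time* $t(z)$ is $2z+1$ if it is left and $2(n-1-z)+1$ if it is right. The time of a difference $d$ is $t(d)=n-d$. If an edge joins a left label $x$ to a right label $y$ and uses $d$, then
$$t(x)+t(y)=2t(d).\tag{2.1}$$

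In a hypergraph with nonnegative edge weights, the *load* of a vertex, or of a pair of vertices, is the total weight of the edges containing it. The weights form a *fractional matching* if all vertex loads are at most 1.

We write $x^+=\max(x,0)$. Hierarchies $a\ll b$ are chosen from right to left, and "whp" means with probability tending to 1.

## 3. Overview of the proof

We work in order of increasing time, from the ends of the label interval towards its middle. Our main tool, Lemma 6.2, says that three slightly perturbed intervals can be partitioned into zero-sum triples whenever the two obvious necessary conditions hold.

### 3.1. Trees with few leaves

Such a tree consists mostly of paths of vertices of degree two. We label it in four steps.

1. **Absorber step.** Set aside some flexible labels and differences near the middle, together with paths that can absorb whichever of them we do not use.
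2. **Skeleton step.** Label the vertices of degree other than two, and a few more.
3. **Hairpin step.** Cover all other labels by paths, called *hairpins*, which grow at both ends in layers. Each layer is one application of Lemma 6.2.
4. **Packing step.** String the hairpins together to form the missing paths of $T$.

Summing (2.1) forces the number of hairpins at time $t$ to be about $\sqrt{H(t)}$, for a function $H$ determined by the skeleton. The packing step needs many more hairpins than leaves. We therefore label some branch vertices early, in a way that makes $H$ grow quadratically.

### 3.2. Trees with many leaves

For Theorem 1.2 it remains to treat trees of bounded degree with linearly many leaves. We cover the largest differences greedily and label most of the tree by a hypergraph matching. The last leaves are attached using Lemma 6.2 inside random sets.

## 4. Proving Theorem 1.3

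Let $T$ have $L=\theta^2n\ge2$ leaves. In Sections 4, 7 and 8 we assume that
$$\theta\ll\eta\ll\mu\ll q\ll\zeta\ll\beta\ll\varepsilon\ll\xi\ll1,$$
where all constants other than $\theta$ are fixed. Constants in $O(\cdot)$ are absolute, and $C$ denotes a constant depending only on $\beta,\varepsilon,\xi$, which may change from line to line. Put
$$w=\theta n,\qquad \rho=w/\zeta^2,\qquad M=\lceil\mu w\rceil .$$
Thus $L=\theta w$ and $w\ge2/\theta$. A label is *central* if it is within $\rho$ of $n/2$, and *inner* if it is within $\zeta\rho$ of $n/2$. A difference is *small* if it is at most $\zeta\rho$.

We deduce the theorem from two lemmas, proved in Sections 7 and 8.

**Lemma 4.1.** *There are a set $X_0$ of labels and a set $D_0$ of differences, some elements of which are called flexible, with the following properties.*

**(A1)** *$|X_0|=O(q\rho)$ and $0\le|X_0|-|D_0|\le\eta w$. The labels in $X_0$ are within $4\rho$ of $n/2$ and are not inner, and the flexible ones are central. The differences in $D_0$ are at most $5\rho$ and are not small.*

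**(A2)** *Delete any $2M$ flexible labels, $M$ even flexible differences and $M$ odd flexible differences. Then the rest of $X_0$ can be partitioned into absorbing paths which use each remaining difference of $D_0$ exactly once. The ends and orders of these paths do not depend on what was deleted. The ends are central and the orders are $O(1/\eta)$.*

**(A3)** *For any distinct central labels $y,y'$ and either parity, at least $q^3\rho/2$ flexible labels $x$ of that parity are such that $|x-y|$ and $|x-y'|$ are distinct and flexible. For each small $d$, there are at least $q^2\rho$ flexible labels $x$ with $x+d$ flexible.*

**Lemma 4.2.** *Suppose that $X_0,D_0$ satisfy (A1). Then there are a set $W\subseteq V(T)$ containing all vertices of degree other than two, an injective labelling $f$ of $W$, and a family $\mathcal P$ of paths, with the following properties.*

**(B1)** *The labels are partitioned by $f(W)$, $X_0$ and the paths in $\mathcal P$. The edges of $T[W]$ and of these paths use distinct differences outside $D_0$. Every other difference outside $D_0$ is small.*

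**(B2)** *$T-W$ has at most $CL$ components. Each is a path of order at least 5 whose two neighbours in $W$ have central labels. The labels of the vertices of odd degree have sum $\binom n2$ modulo 2.*

**(B3)** *$|\mathcal P|\le C\eta w$, and each path in $\mathcal P$ has central ends and order at most $4\theta^{-3/2}/\eta$. The paths of order at most $3\theta^{-0.9}$ have total order at least $\theta^{-0.8}w/C$.*

**Proof of Theorem 1.3.** Call the components of $T-W$ *gaps*, and let $b$ be their number. There are $a=|X_0|-|D_0|$ absorbing paths. Since $T[W]$ has $|W|-b-1$ edges, the number of unused differences outside $D_0$ is
$$u=b+|\mathcal P|+a\le C\eta w.$$
By (A3) we can realise these differences greedily as disjoint edges between flexible labels. Call these edges, the paths in $\mathcal P$ and the absorbing paths *items*.

We fill each gap with items, joined to each other and to $W$ by *connections* that have at least five internal vertices. A gap with $j$ items needs $j+1$ connections. Hence there will be $2u$ connections, with $2M-2u$ internal vertices and $2M$ edges in total.

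To distribute the items, reserve five vertices in each gap and charge $s+5$ for an item of order $s$. The capacity exceeds the total charge by $2M-12u\ge M$. Insert the items in decreasing order, and suppose that an item of order $s$ fits nowhere. Then the unused capacity is less than $b(s+5)\le C\theta ws$. But it is at least $M$ plus the total order of the items not yet inserted. If $s\le3\theta^{-0.9}$ this is impossible, as $C\theta^{0.1}w<M$. Otherwise (B3) gives $\theta^{-0.8}w\le C\theta^{-0.5}w/\eta$, which is also false. So all items fit. Lengthen the connections to fill the gaps exactly.

Next we choose the parities of the internal labels of the connections. In any labelling, the differences on the edges have the same sum modulo 2 as the labels of the vertices of odd degree. By (B1), (B2) and (A2), the number of odd edges in the connections is therefore congruent to $M$ modulo 2. Within each connection we can achieve any number of odd edges of the correct parity. As $2u\le M$, we can arrange that the total is exactly $M$.

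Now choose the internal labels one at a time, using (A3) and flexible labels and differences only. This is possible since $M$ is much smaller than $q^3\rho$. We have used $2M$ flexible labels, $M$ even flexible differences and $M$ odd ones, so (A2) completes a graceful labelling. ∎

## 5. Tools

### 5.1. Probabilistic tools and hypergraph matchings

**Theorem 5.1** (McDiarmid [11])**.** *If $Z$ is a function of independent variables, and changing the $i$th changes $Z$ by at most $c_i$, then $\mathbb P(|Z-\mathbb EZ|\ge t)\le2\exp(-2t^2/\sum c_i^2)$.*

All our counts of configurations in random sets follow from this and a union bound over polynomially many choices.

**Theorem 5.2** (Kahn [8])**.** *For all $r$ and $\eta>0$ there is $\alpha>0$ such that the following holds. If a hypergraph with edges of size at most $r$ has a fractional matching of total weight $N$ with all pair loads at most $\alpha$, then it has a matching of size at least $(1-\eta)N$.*

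**Lemma 5.3.** *Consider a weighted multi-hypergraph with $O(N)$ vertices, bounded edge sizes and pair loads $O(1/N)$. Assign random classes to the vertices independently. Suppose that each edge prescribes a class for each of its vertices, which that vertex receives with probability $\Omega(1)$. Keep the edges whose prescriptions are met, and divide the weight of each by the probability of this event.*

*Then whp every vertex $z$, of class $a$ say, has load $\ell/\mathbb P(z\text{ has class }a)+o(1)$, where $\ell$ is the original weight of the edges that prescribe $a$ for $z$.*

*Proof.* This is the expected load given the class of $z$. Each other class affects the load by $O(1/N)$, so Theorem 5.1 applies. ∎

### 5.2. Robustly matchable bipartite graphs

**Lemma 5.4** ([5, Lemma 5.5])**.** *For all large $m$ there is a 256-regular bipartite graph with $7m$ vertices on each side, $2m$ of which are flexible, with the following property. If we delete the same number of flexible vertices from each side, and this number is at most $m$, then the rest has a perfect matching.*

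### 5.3. Combs

A *comb* in a rooted tree consists of a downward path, its *spine*, together with some children of spine vertices that are not on the spine, its *teeth*.

**Lemma 5.5.** *For every $K$ there is $c_K>0$ such that every rooted $n$-vertex tree with $L\ge1/c_K$ leaves contains disjoint, pairwise non-adjacent combs with the following properties. Each spine has order at most $n/(c_KL)$. The teeth of each comb form groups of size $K$, and there are at least $c_KL$ groups in total. A comb has more than one group only if its spine is a single vertex.*

*Proof.* Mark the childless vertices. While possible, take a deepest vertex $v$ with at least $2^K$ marked descendants, and remove the subtree $S$ formed by $v$ and its descendants.

If $v$ has $d\ge K$ children in $S$, then $S$ has at most $d2^K$ marks and gives $\lfloor d/K\rfloor$ groups, with spine $v$. Otherwise $S$ has at most $K2^K$ marks. Descend from $v$, always to a child with the most marks below it. The product of the numbers of children on the way is at least $2^K$, so this path has at least $K$ teeth.

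We obtain at least $(L-1-2^K)/(K2^{K+1})\ge3c_KL$ groups. Discard the at most $c_KL$ combs whose spines are too long. Contracting the other combs gives a tree, and one of its two colour classes contains at least half of the remaining groups. ∎

## 6. Partitioning sets into zero-sum triples

A *triple* is a point of $\mathbb Z^3$ with coordinate sum zero. Multisets $A_1,A_2,A_3$ of integers, whose elements have *types* 1, 2 and 3, are *balanced* if they have equal sizes and their elements sum to zero.

We treat two models together. Each has a convex polygon $\Omega$ in the plane $z_1+z_2+z_3=0$, a density $g$ on $\Omega$, and sets $S_i\subseteq[-a_ik,a_ik]$. We write $f_i$ for the $i$th marginal of $g$, which is supported on $[-a_i,a_i]$.

**Model I.** Let $a_i=1$, let $\Omega=\{|z_i|\le1\}$ and let $g=\max|z_i|$. The marginals of this well-known density are $f_i(y)=y^2+2\int_{|y|}^1s\,ds=1$. Let $S_i$ contain all integers in $[-k,k]$.

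**Model II.** Let $(a_1,a_2,a_3)=(1,\frac25,\frac45)$, let $\Omega=\{|z_i|\le a_i,\ |2z_2+z_3/2|\le1\}$, and let $g$ be a small constant $\kappa$. The $f_i$ are even, concave on their supports and positive at the endpoints. The symmetry $(z_2,z_3)\mapsto(-z_3/2,-2z_2)$ of $\Omega$ gives
$$f_2(y)=2f_3(2y).\tag{6.1}$$
Independently, put each integer $y\in[-k,k]$ into $P$ with probability $f_1(y/k)$, into $X$ with probability $f_2(y/k)$, or into neither. Put each integer $d\ge1$ into $D^+$ or $D^-$ with probability $f_3(d/k)$ each, or into neither. Let $S_1=P$, $S_2=-X$ and $S_3=D^+\cup(-D^-)$.

In this section $k\to\infty$, and in Model II constants may depend on $\kappa$.

**Lemma 6.1.** *In either model there is $\varepsilon_1>0$ such that whp the following holds. If $A_i\subseteq S_i$ are balanced and $|S_i\setminus A_i|\le\varepsilon_1k$, then the triples in $A_1\times A_2\times A_3$ have nonnegative weights $O(1/k)$ for which every element has load 1.*

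*Proof.* Give a triple $z$ the weight $\omega(z)=g(z/k)/\big(k\prod_if_i(z_i/k)\big)$. Whp all loads within the $S_i$ are $1+o(1)$. So the loads $\ell(y)$ within the $A_i$ are $1+O(\varepsilon_1)$.

For a function $\phi$ on the disjoint union of the $A_i$ and a triple $z$, write $\phi(z)=\phi(z_1)+\phi(z_2)+\phi(z_3)$. Define a symmetric matrix $G$ by
$$(G\phi)(y)=\sum_{z\ni y}\omega(z)\phi(z).$$
Its kernel contains the three-dimensional space $\mathcal K$ of functions equal to $\lambda y+c_i$ on $A_i$, where $c_1+c_2+c_3=0$. We claim that all other eigenvalues of $G$ are at least a constant $c>0$.

On $\bigoplus_iL^2(f_i\,dy)$, let $Q$ be the integral operator with kernel $g/(f_if_j)$ between the summands $i\ne j$. It is compact, and
$$\langle\phi,(I+Q)\phi\rangle=\int_\Omega g\,(\phi_1+\phi_2+\phi_3)^2 .$$
If this vanishes, then smoothing and differentiating shows that the $\phi_i$ are affine with a common slope. So $I+Q$ has a three-dimensional kernel, and the rest of its spectrum is at least some $2c>0$.

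The diagonal of $G$ is $\ell$. Its entry at $(z_1,z_2)$ is $g/(kf_1f_2)$ times $\mathbf 1[z_3\in A_3]/f_3$, and similarly for the other pairs of types. Replacing $A_3$ by $S_3$ here changes the norm by $O(\varepsilon_1)$, by considering row and column sums.

Replacing $\mathbf 1[z_3\in S_3]/f_3$ by 1 then changes the norm by $o(1)$ whp. Indeed, the error matrix on the full integer ranges has entries $O(1/k)$ with mean zero. All but $O(k^3)$ of its 4-cycles consist of independent entries, so the fourth powers of its singular values have expected sum $O(1/k)$.

Finally, divide $[-a_i,a_i]$ into $|A_i|$ intervals of equal $f_i$-measure and assign them to the elements of $A_i$ in increasing order. The interval of $y$ is within $O(\varepsilon_1)$ of $y/k$. This turns the modified off-diagonal part of $G$ into an integral operator whose kernel tends in $L^2$ to that of $Q$ as $\varepsilon_1\to0$ and $k\to\infty$. The claim follows from the min-max principle.

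As the $A_i$ are balanced, $1-\ell$ is orthogonal to $\mathcal K$. So $G\phi=1-\ell$ has a solution with $\|\phi\|_2=O(\varepsilon_1\sqrt k)$. The equation itself gives
$$\ell(y)|\phi(y)|\le|1-\ell(y)|+O(\|\phi\|_1/k)=O(\varepsilon_1).$$
The weights $\omega(z)(1+\phi(z))$ are as required. ∎

**Lemma 6.2.** *In either model there is $\varepsilon_0>0$ such that whp the following holds. Let $A_i$ be balanced multisets in $[-a_ik,a_ik]$, each obtained from $S_i$ by at most $\varepsilon_0k$ additions and deletions, with $0\notin A_3$ in Model II. Then they can be partitioned into triples.*

*Proof.* Fix an interior point $o$ of $\Omega$ with $o_3\ne0$. Let $B_j$ consist of the three intervals $[-a_ik,a_ik]$, each shrunk towards $o_ik$ by a factor $\lambda^j$. The $a_i$ satisfy strict triangle inequalities. So we can fix $\lambda<1$ such that every element of $B_j$ lies in $\Omega(k)$ triples whose other entries are in $B_{j+1}$.

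Translate by a triple close to $ko$, so that the $B_j$ shrink towards 0. Let $b$ be a small constant times $k$. Then the elements in $[-200b,200b]$, of all three types, belong to the $S_i$ independently. Fix $s$ with $B_s\subseteq[-b,b]$. Whp the following hold.

(i) For $j\le s$, every element of $B_j$ (other than the one excluded in Model II) lies in $\Omega(k)$ triples whose other entries are in $B_{j+1}$ and in the sets $S_i$.

(ii) Take at most 18 forms $at+c$ with $a\in\{\pm1,\pm2\}$, each with a type, such that forms of the same type are distinct. Suppose that they lie in $[-200b,200b]$ for all $t\in[1,b]$. Then $\Omega(k)$ values $t\in[1,b]$ give distinct elements of the corresponding $S_i$.

Deleting an element destroys $O(1)$ of the choices in (i) and (ii). Take
$$\eta'\ll q_1\ll\dots\ll q_s\ll q'\ll\varepsilon_0\ll\varepsilon_1,b/k.$$
Cover the added elements greedily by (i). We may then assume that $A_i\subseteq S_i$, with $O(\varepsilon_0k)$ elements missing.

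*The absorber.* In each type, declare each available pair $\{y,-y\}$ with $0<y\le30b$ *flexible* with probability $q'$. Add further pairs from this range to obtain $2m$ flexible and $5m$ other pairs of each type, where $m=\Theta(q'k)$. Place one copy of the graph of Lemma 5.4 between types 1 and 2, and another between types 3 and 2.

For each path $\pm u,\pm v,\pm w$ through types 1, 2, 3, we choose a private set $R$ such that both $R$ and $R\cup\{\pm u,\pm v,\pm w\}$ can be partitioned into triples. Assume $u,v,w>0$. If $u+v=w$, take $R=\varnothing$. Otherwise put $\sigma=u+v+w$, and take $j\in\{-1,-2\}$ with $j\ne\sigma-2v$. Let $R$ consist of the entries of the four triples
$$(-2t,\ t,\ t),\qquad(-2t-\sigma,\ t+j,\ t+\sigma-j),$$
$$(-v-t,\ 2t+\sigma-w,\ -u-t),\qquad(v-t-\sigma+j,\ 2t+w,\ u-t-j).$$
The same entries, together with $\pm u,\pm v,\pm w$, form the six triples
$$(u,\ t,\ -u-t),\qquad(-u,\ t+j,\ u-t-j),\qquad(-v-t,\ v,\ t),$$
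$$(v-t-\sigma+j,\ -v,\ t+\sigma-j),\qquad(-2t-\sigma,\ 2t+\sigma-w,\ w),\qquad(-2t,\ 2t+w,\ -w).$$
Private forms of the same type are distinct, so by (ii) we can choose all the sets $R$ disjointly. By Lemma 5.4, the absorber can be partitioned into triples after we remove equally many flexible pairs of each type, provided this number is at most $m$.

*The reservoirs.* For $j=s,\dots,1$, take a $q_j$-random set of unused elements of $B_j$. Using (i), extend it to a union $R_j$ of $O(q_jk)$ disjoint triples inside $B_j$. Each element of $B_{j-1}$ now lies in $\Omega(q_j^2k)$ triples whose other entries are in $R_j$.

The elements outside the absorber and the reservoirs are balanced. By Lemma 6.1 and Theorem 5.2, we can cover all but $\eta'k$ of them by disjoint triples. Cover the rest greedily using $R_1$, then cover the rest of $R_1$ using $R_2$, and so on. This leaves a balanced set of $O(q_sk)$ elements in $[-b,b]$.

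*Absorbing.* Split this set into parts $T_1,\dots,T_\ell$, each with one element of each type. Order them so that the partial sums $\sigma_i$ lie in $[-3b,3b]$. For $i<\ell$ choose flexible pairs $\pm u_i,\pm v_i,\pm w_i$ with $(u_i,v_i,w_i)=(t,t,-2t-\sigma_i)$ for some $t\in[1,b]$. The sets
$$T_i\cup\{u_i,v_i,w_i\}\cup\{-u_{i-1},-v_{i-1},-w_{i-1}\},$$
with undefined terms omitted, are balanced and lie in $[-5b,5b]$. Split them into minimal balanced sets.

Consider a minimal set that is not a triple. List it as $z_1,\dots,z_{3r}$, where $r\le3$ and $z_j$ has type $j$ modulo 3. Put $y_j=t-z_1-\dots-z_j$, of type $j+2$, so that $y_0=y_{3r}$. By minimality, the forms $\pm y_j$ of any one type are distinct. Choose $t\in[1,b]$ so that all $\pm y_j$ are unused flexible pairs. The triples $\{z_j,y_j,-y_{j-1}\}$ then cover the set and these pairs.

By (ii) and Theorem 5.1, each of these choices has $\Omega(q'^9k)$ options before any flexible pair is used. We use only $O(q_sk)$ pairs, equally many of each type. So all choices are possible, and the absorber finishes the partition. ∎

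## 7. Constructing the absorber: proof of Lemma 4.1

Write labels relative to $\lfloor n/2\rfloor$. Declare each central label that is not inner, and each difference in $(\zeta\rho,2\rho]$, flexible with probability $q$. Fix an outcome in which (A3) holds and there are $\Theta(q\rho)$ flexible labels, even differences and odd differences.

Call a label or difference *available* if it is not inner, small, flexible or previously chosen. Only $O(\zeta\rho)$ of them will ever be unavailable.

### 7.1. Switchers

A *switcher* for two labels, or for two differences, is a path with two states. These have the same ends and order, and use the same labels and differences, except that each state uses a different one of the two given elements.

For labels $x\ne x'$, the two states are
$$p,\ x,\ x+x'-p\qquad\text{and}\qquad p,\ x',\ x+x'-p.$$
Both use the differences $|p-x|$ and $|p-x'|$.

For differences $d\ne d'$ of the same parity, put $p'=p+(d-d')/2$. The two states are
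$$p,\ p+d,\ p-d',\ p'\qquad\text{and}\qquad p,\ p-d',\ p+d,\ p'.$$
Both use $d+d'$ and $(d+d')/2$, which must be available. In each case $p$ is a free central parameter.

### 7.2. Selectors

Let $r_1,\dots,r_{256}$ be central labels, or differences at most $2\rho$ of a common parity. We build a family of paths which uses a fixed private set together with any one chosen $r_i$.

Choose available labels $a\in[-\rho,-\rho/2]$ and $b\in[\rho/2,\rho]$ of the same parity. Choose an available central label $z$, and available differences $c,c'\le2\rho$ of the same parity, equal to that of the $r_i$ if these are differences. Define the $i$th *target* to be $(r_i,c,c')$ if the $r_i$ are labels, and $(z,r_i,c')$ otherwise. We discard whichever of $z,c$ does not occur.

For each $i$, choose $x_i\in[-\rho/2,\rho/2]$ with $x_i-a\equiv c'\pmod 2$. Add three switchers, which exchange the label $x_i$ and the differences $x_i-a$ and $b-x_i$ with the three entries of the $i$th target.

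The six differences that depend on $x_i$ alone are distinct nonconstant linear functions of $x_i$. So we can choose $x_i$, and then the parameters $p$, so that all new labels and differences are distinct and available.

To select $r_i$, take the path $a,x_i,b$ and let the three switchers of index $i$ use the target. All other switchers use their own $x_j$, $x_j-a$ and $b-x_j$. Apart from $r_i$, the elements used do not depend on $i$. We call this family of paths a *selector*.

### 7.3. Proof

Treat labels, even differences and odd differences separately. In each case, add at most one flexible element so that there are $2m$ of them, and choose $5m$ further available elements from the same range. Identify these $7m$ elements with one side of the graph of Lemma 5.4.

Delete $2M$ flexible vertices from the other side in the case of labels, and $M$ in the other two cases. For each remaining vertex on that side, build a selector for its neighbours. After the deletions in (A2), a perfect matching tells each selector what to select.

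We have built $O(q\rho)\le w$ paths. Join them in batches of at most $\lceil2/\eta\rceil$ through new central labels, and add a new central label at both ends of each batch, always using available differences. The resulting paths satisfy (A1) and (A2). ∎

## 8. Covering by long paths: proof of Lemma 4.2

### 8.1. The skeleton

Let $J=\lceil1/\varepsilon\rceil$, let $\Theta$ be the least multiple of $2J$ with $\Theta\ge\theta^{-2}/\beta$, and put $m=\lfloor n/(1000\Theta)\rfloor$. Let $j_0$ be least with $1.8^{j_0}\varepsilon\ge2000$, and put $K=10(j_0+2)$.

Delete a leaf $u^*$ and root the rest of $T$ at its neighbour. If $m\ge1$, apply Lemma 5.5 and keep exactly $m$ groups, together with their spines. In each group, assign ten teeth to each *level* $j\in\{0,\dots,j_0\}$, and call the last ten *spare*. The spine vertices and the teeth with levels are the *outer* vertices.

Let $W$ consist of the outer vertices, their neighbours and all vertices of degree other than two, together with any remaining component of order less than 5. Since $\sum_v(d(v)-2)^+\le L$, the set $W$ has $O(L)$ non-outer vertices and $T-W$ has $O(L)$ components.

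We label $W-u^*$ with parents before children. On reaching the top of a spine we label all outer vertices of its comb. Number the groups in this order. The elements of $X_0$ and $D_0$ count as used.

**(a)** A non-outer vertex receives an unused central label that is not inner. If its parent is labelled, the difference to the parent must be unused and not small, and it must be odd if the parent is outer. Only $O(\zeta\rho)$ labels of the correct parity are ruled out.

**(b)** For a spine whose first group is $i$, choose a new integer $j\in[3i,6i)$ and $\tau_i\in\{j\Theta+1,j\Theta+3\}$. Give its vertices the labels of times $\tau_i,\tau_i+2J,\dots$, alternately left and right. We require the edge from its top to the parent to use an even difference not used by an earlier such edge. Each earlier spine rules out at most two values of $j$, so this is possible. As $\beta\ll\varepsilon$, the spine ends before time $\tau_i+\varepsilon\Theta/10$. For any further group $i'$ of this comb, put $\tau_{i'}=7i'\Theta$.

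**(c)** Consider a tooth of level $j$ in group $i$, whose parent has time $p$. Put $s_j=\min\{(1+1.8^j\varepsilon)\tau_i,\ 0.4n\}$ and choose an integer $s\in[s_j,s_j+\varepsilon\tau_i/100]$. Give the tooth the label of time $2s-p$ on the side opposite its parent, so that its edge uses the difference of time $s$. We avoid the labels and differences of the at most $Ki$ earlier teeth, and the residues modulo $2J$ that spines can use. As $\tau_i\ge3i\Theta$, there are many choices.

Call an edge between an outer and a non-outer vertex *long*. The differences of long edges have times in $[0.49n,0.92n]$. Those of edges between outer vertices have times at most $0.41n$, and those between central labels have times at least $0.99n$. Hence all differences used are distinct.

Finally, label $u^*$ as in (a), but choose its parity so that (B2) holds.

### 8.2. The height function

Call the labels and differences used so far *removed*, and the others *free*. Our paths will give each free label $z$ degree $c(z)=2$, except for a few *retired* labels with $c(z)=1$. Each retired label will lead to the removal of one further long edge and its central end. We will ensure that
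$$\text{at most }\theta^3t\text{ labels of time at most }t\text{ are retired.}\tag{8.1}$$
For $t\le n$, define
$$H(t)=\frac12\sum_{z\text{ free}}c(z)\,(t-t(z))^+-\sum_{d\text{ free}}(t-t(d))^+,\qquad E(t)=2\sqrt{H(t)}.$$
Let $h_0$ be a large constant depending on $\varepsilon$.

**Lemma 8.1.** *If (8.1) holds, then the following hold for $2h_0^2\le t\le t'\le n$.*

**(P1)** *$(\sqrt t+\theta t)/C\le E(t)\le C(\sqrt t+\theta t)$.*

**(P2)** *$E(t')\ge(1-O(\varepsilon))E(t)$. If $t'\le t+3E(t)$ or $t\ge(1-\theta^{1/20})n$, then also $E(t')\le(1+O(\varepsilon))E(t)$.*

**(P3)** *Only $O(\varepsilon E(t))$ labels and differences with times within $3E(t)$ of $t$ are removed or retired. On either side, the sum of $c(z)$ over the free labels of time at most $t$ differs by $O(\varepsilon E(t))$ from the number of free differences of time at most $t$.*

*Proof.* With nothing removed or retired, $H(t)=t/2+O(1)$. From its own time onwards, a removed difference raises the slope of $H$ by 1, a removed label lowers it by 1, and a retired label lowers it by $1/2$.

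The elements of $X_0\cup D_0$, the removed central labels and the differences between them number $O(q\rho)$ and have times $n-O(\rho)$. They change $H$ by $O(q\rho^2)$, and only for $t\ge0.99n$. Since $q\ll\zeta\ll\beta$, this is negligible in all three statements, and we ignore them.

By time $t$, at most $C\theta^2t$ spines have begun, and at most $C\theta^2t$ elements outside the spines are removed or retired. Each spine lowers the slope by 0 or 1. This gives the upper bound in (P1).

Each long edge, and each tooth with a level together with its edge, contributes nonnegatively to the slope. A tooth of level $j$ contributes 1 between the times $s$ and $2s-p$. These intervals overlap for consecutive levels, and together they cover $[(1+2\varepsilon)\tau_i,\min(2000\tau_i,0.7n)]$. Each spare tooth contributes 1 from time $0.51n$ onwards. So the teeth of group $i$ contribute at least 10 throughout $[(1+2\varepsilon)\tau_i,\min(2000\tau_i,n)]$.

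Suppose that $m\ge1$ and $t\ge100\Theta$, and put $y=\min(t/(8\Theta),m)$. As $t\le2000m\Theta$, every group $i\in[y/3,y]$ contributes at least 10. There are at least $y/2$ such groups, and at most $8y/3$ spines have begun. So the net contribution to the slope is at least $2y\ge t/(1000\Theta)$. By (8.1), the retired labels cost less than half of this.

Up to a time $t\le100\Theta$, no label is retired and at most 33 spines have begun. Each is outweighed by its teeth except during an interval of length at most $2\varepsilon t$, so the total decrease is $O(\varepsilon t)$. If $m=0$, there are no outer or retired labels, and $\theta^2t^2\le Ct$.

This proves the lower bounds in (P1) and (P2). The upper bound in (P2) follows since the slope is $O(1)+C\theta^2t$. For (P3), note that $C\theta^2t\le\varepsilon E(t)$. Moreover, a spine removes one difference every $2J$ units of time, and one label on each side every $4J$ units. ∎

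### 8.3. Growing the hairpins

A *hairpin* starts as a single label, its *birth*, which counts as both of its ends. At any moment the $e$ ends of the active hairpins lie on one side. A *step* of size $v\ge e$ takes the block $V$ of the next $v$ free labels on the other side. It makes $v-e$ of them births and matches the old ends to the others. There are then $2v-e$ ends.

*The start.* Write $a_i=i$ and $b_i=n-1-i$, and begin with the birth $a_0$. For $h=1,\dots,h_0$ and $0\le i<h$, add the edges
$$a_{(h-1)^2+i}\,b_{h^2+i}\qquad\text{and}\qquad a_{h(h-1)+i}\,b_{h(h-1)+i}.$$
Then, if $h<h_0$, add the birth $a_{h(h+1)}$ and the edges
$$b_{h(h-1)+i}\,a_{h^2+h+1+i}\qquad\text{and}\qquad b_{h^2+i}\,a_{h^2+i}.$$
The index sums in these two steps run through $[2h^2-2h,2h^2)$ and $[2h^2,2h^2+2h)$. So we use exactly the differences of times at most $2h_0^2$. We finish with $e=2h_0=E(2h_0^2)$ ends, which form an interval.

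*A general step.* Suppose that $N$ edges have been built, using the set $U$ of differences. Let the *current time* $t$ be the time of the $N$th earliest free difference. We maintain the property that $U$ consists of the $N$ earliest free differences, apart from exchanges at times within $2\xi^{1/3}e$ of $t$.

**Claim.** *Suppose that $E(t)\le e\le v$ and $(1+\xi/2)E(t)\le v\le(1+10\xi)E(t)$. Then we can make a step of size $v$, provided that $v$ free labels remain.*

*Proof of claim.* Make the earliest $v-e$ labels of $V$ births. This determines all degrees $\deg(z)$ after the step. Let $N'=N+e$, let $U^0$ consist of the $N'$ earliest free differences, and let $t'$ be the last of their times. By (2.1), the differences used after the step must have total time $\frac12\sum_z\deg(z)t(z)$. This exceeds the total time of $U^0$ by the integer
$$\Lambda=\frac12\sum_{t(z)\le t'}(c(z)-\deg z)(t'-t(z))+\frac12\sum_{t(z)>t'}\deg(z)(t(z)-t')-H(t'),\tag{8.2}$$
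where the sums are over free labels. To obtain this formula, use $\sum_z\deg(z)=2N'$ and the definition of $H$.

The degrees on each side sum to $N'$. On the side of the old ends, every label reached so far now has degree $c(z)$. By (P3), these labels stop at time $t'+O(\varepsilon e)$, so this side contributes $O(\varepsilon e^2)$ to (8.2).

On the other side, the sum of $c(z)$ over the labels reached is $N'+2v-e$. By (P3), the times in $V$ therefore run from $t'-e+O(\xi e)$ to $t'+e+O(\xi e)$. Hence $\Lambda\le e^2/4-H(t')+O(\xi e^2)=O(\xi e^2)$.

All terms in the two sums are nonnegative. Each $z\in V$ gives a term of at least $|t(z)-t'|$, and these times are distinct odd integers. So by (P2),
$$\Lambda\ge(v^2-1)/4-H(t')\ge\xi H(t)/3.$$
(In the very last step $V$ straddles $n/2$. We then regard all of $V$ as lying on the side from which it is taken. This changes $H(t')$ by only $O(\varepsilon e^2)$, because the count (8.3) below gives $t'\le n-e/2$.)

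Put $r=\xi^{1/3}e$ and write $\Lambda$ as a sum of at most $4\Lambda/r$ integers in $[r/4,r/2]$. For each such integer $s$, exchange an element of $U^0$ for a free difference outside $U^0$ whose time is larger by $s$. By (P3), there are at least $r/5$ options for each exchange. Since $\Lambda\le r^2/100$, we can make the exchanges disjointly. We obtain a set $U'\supseteq U$ of size $N'$ with the required total time.

Consider the old ends, the labels of $V$ other than the births, and $U'\setminus U$. With suitable signs, these three multisets are balanced. Up to $O(\xi^{1/3}e)$ errors, each is an interval of length $e$, and each lies in an interval of length $(1+O(\xi^{1/3}))e$. So after translation by a triple, Lemma 6.2 in Model I gives the required matching. ∎

We make steps of size $v=\max\{e,\lceil(1+\xi)E(t)\rceil\}$. After each step that ends at a time at most $n/3$, we *retire* every hairpin that has taken part in $\theta^{-3/2}$ steps. Its ends become retired labels and it stops growing. By (8.1), this changes $e$ and $H$ near the current time by factors $1+O(\varepsilon)$.

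By (P2), the inequalities $E(t)\le e\le(1+4\xi)E(t)$ are preserved. Indeed, a step with births leaves at most $(1+3\xi)E(t)$ ends, and a step without births does not increase $e$.

We now verify (8.1) inductively. Each step advances the time by at least $E(t)$. By (P1), there are at most $C/\theta$ steps before time $\theta^{-2}$. There are also at most $C\theta^{-1}\log(t_2/t_1)+1$ steps between any times $t_1<t_2$. Thus a hairpin retired by time $2t$ was born by time $t_1=t\exp(-\theta^{-1/2}/C)$, and $t_1\ge\theta^{-2}$. At most $C\theta t_1\le\theta^3t/2$ hairpins are born by then, as required.

When the time passes $n/3$, extend each retired end by an edge to a new central label that is not inner, using a new difference. These are long edges, so their differences have not yet been reached. Every hairpin will have order at most $3\theta^{-3/2}$.

*The finish.* Stop using the above rule when the number $R$ of free labels not yet reached first falls below $\theta^{-0.9}e$. Let $v_0$ be the size given by the rule, plus $\lceil\theta^{0.1}e\rceil$. Put $j=\lfloor(R-v_0)/(2v_0-e)\rfloor$, so that $\theta^{-0.9}/2\le j\le\theta^{-0.9}$.

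Make a step of the largest size $v$ satisfying $v+j(2v-e)\le R$. Then make $j$ steps without births, except that the last one also takes the at most $2j$ remaining labels as births. By (P2), the Claim applies to all these steps. Call $\lceil\theta^{0.1}e\rceil$ of the hairpins born in the first of them *reserved*. Each has order $2j+1$, so they will give the last statement of (B3).

Counting vertices and edges shows that, after any step, the number of unused free differences is
$$\#\{\text{free labels not reached}\}+\#\{\text{hairpins}\}+\#\{\text{components of }T-W\}+|X_0|-|D_0|.\tag{8.3}$$
Let $D$ be its final value, so that $w/C\le D\le Cw$. No inner label or small difference was removed. Hence the last block is an interval $I$ of inner labels, with $|I|=2D+O(\eta w)$. The unused free differences contain $[1,D-r]$ and are contained in $[1,D+r]$, where $r=O(\xi^{1/3}D)$.

### 8.4. Joining the hairpins

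We first construct a fractional matching on the sets $\{x,y,|x-y|\}$, where $x,y\in I$ and $|x-y|$ is unused.

Choose $N=2D/3+O(r)$ such that the $N$ largest unused differences have sum $N^2+O(N)$. Take the first $N$ labels of $I$ and the next $N$ labels. Their sums differ by $N^2$. After deleting $O(1)$ elements from each of these three sets, they are balanced, with suitable signs. So Lemma 6.1 in Model I applies.

What remains is an interval of labels and the differences $[1,D-N]$. Repeat the argument until fewer than $\eta w$ differences remain, which takes $O(\log(C/\eta))$ rounds. Ignore the $O(\eta w)$ labels that may be missing from $I$ at the end. We obtain a fractional matching of total weight $D-O(\eta w)$, with weights $O(1/(\eta w))$.

Regard each label of $I$ as an end of its hairpin. Delete the sets that meet a reserved hairpin or contain both ends of one hairpin. This loses weight $o(w)$ as $\theta\to0$.

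Put $h=\lceil1/\eta\rceil$. Give each hairpin a random direction and a random number in $\{1,\dots,h\}$. Keep only the sets that join the head of a hairpin numbered $i$ to the tail of one numbered $i+1$, for some $i$, and multiply their weights by $2h$. By Theorem 5.1, whp all loads are at most $1+o(1)$ and the total weight is at least $D-C\eta w$.

Theorem 5.2 gives a matching of size at least $D-C\eta w$. Its edges join the hairpins into paths, each containing at most $h$ hairpins. By (8.3) there are at most $C\eta w$ paths. They form the required family $\mathcal P$. ∎

## 9. Trees with many leaves: proof of Theorem 1.2

By Theorem 1.3, we may assume that $T$ has maximum degree at most $\Delta$ and at least $\delta n$ leaves, where $\delta>0$ is fixed. We now use the constants
$$1/n\ll\eta\ll1/R\ll\gamma\ll\tau\ll\sigma\ll1/K\ll\nu\ll\kappa\ll\delta,1/\Delta .$$
Implicit constants may depend on $\kappa,\delta,\Delta$. Let $F=2\lfloor\sigma n\rfloor$.

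Choose a set $W$ of at most $n/R+1$ vertices such that the components of $T-W$, the *pieces*, have order at most $R$. If $T$ has a vertex of even degree, let $W$ contain one such vertex $v^*$.

By Lemma 5.5 and the pigeonhole principle, there are $c'n$ pairwise non-adjacent combs avoiding $W$, each with $K$ teeth and a spine of the same order $R_0$. Here $c'>0$ and an upper bound for $R_0$ depend only on $K$ and $\delta$, and $R_0\ge K/\Delta$. Take pieces in decreasing order of their density of these combs, until they contain more than $F/R_0$ combs. These *top pieces* have at most $\nu^{\Delta+3}n$ vertices in total. The others are *bulk pieces*.

### 9.1. The largest differences

Direct each spine in the top pieces so that at least half of its teeth hang from its first half, and list the spines one after another. Give their vertices alternately the earliest unused left label and the earliest unused right label. Stop before the first spine that would receive a label of time greater than $F$.

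The differences between consecutive vertices of the list have increasing times. A difference is *missed* if it is jumped over, or if it lies between two spines. Each used label that we skip causes one jump.

Whenever a difference of time $s\le0.6F$ is missed, choose an unlabelled tooth whose parent has time $p\in[2s-F,0.8s]$. We require the label of time $2s-p$ on the side opposite the parent to be unused, and we give it to the tooth. This uses the missed difference.

We show by induction that these choices are possible, and that the number $y(s)$ of missed differences of time at most $s$ is at most $20s/R_0$. The latest spine labels on the two sides differ in time by $O(y(s)+1)$. So the labels skipped by time $s$ have times at most $1.05s$, and were given to teeth for differences of times at most $0.875s$. Hence
$$y(s)\le s/R_0+y(0.875s)\le20s/R_0.$$

No difference of time less than $R_0$ is missed. For $s\ge R_0$, the permitted range of $p$ contains the first halves of at least $s/(5R_0)$ spines. These contain at least $Ks/(10\Delta R_0)$ parents of teeth. Each earlier choice rules out at most two of them, so a choice exists.

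At the end, only labels and differences of times at most $F$ have been used. All but $O(F/R_0)$ of these differences are used, including all those of times at most $0.6F$.

### 9.2. The bulk

Put $k=\lfloor(n-F-1)/2\rfloor$. Translate the labels so that those in $[-k,k]$ all have times greater than $F$. The differences in $[1,2k]$ are unused.

Assign classes to these labels and differences independently, with $P,X,D^+,D^-$ as in Model II. A label is in $X'$ with probability $0.8\nu$ and in $X''$ with probability $0.2\nu$. A difference is in $D'$ with probability $\nu$. All other labels and differences are *ordinary*. Also split $P$ at random into halves $P'$ and $P''$. We fix an outcome in which Lemma 6.2 and all the counts below hold.

Put $h=1-f_2-\nu$. A label $z$ is ordinary with probability $(h-f_1)(z/k)$. By (6.1), a difference $d$ is ordinary with probability $h(d/2k)$.

The bulk pieces contain at least $\delta n/(2\Delta)$ vertices that are adjacent to a leaf of $T$ in the same piece. Choose $\lfloor(1-\tau)k\int f_1\rfloor$ of them as *special parents*, taking them from the pieces in which such vertices are densest. Delete one leaf at each special parent. The pieces containing special parents form *family 1*. Their total order $N_1$ is at most $3\Delta/\delta$ times the number of special parents. The other bulk pieces form *family 2*.

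Since $\int f_1=\int f_2$, we can delete $O(\nu n)$ further leaves from family 2 so that the bulk pieces have total order $\lfloor(1-\tau)k\int h\rfloor$. Put
$$h_1=\frac{N_1f_1}{k\int f_1},\qquad h_2=(1-\tau)h-h_1\ge\frac12 .$$

Place a piece of family $j$ at random as follows. Choose $u\in[-1,1]$ with density proportional to $h_j$, conditioned to be at least $2\gamma$ from $0$, $\pm\frac25$ and $\pm1$. Label one colour class of the piece independently and uniformly within $\gamma k$ of $uk$, and the other within $\gamma k$ of $-uk$.

All these functions are even, and Lipschitz between the excluded points. Sum over all bulk pieces. Up to a factor $1-\tau+O(\gamma)$:

- the expected number of special parents labelled $z$ is at most $f_1(z/k)$;
- the expected number of other vertices labelled $z$ is at most $(h-f_1)(z/k)$;
- the expected number of edges using $d$ is at most $h(d/2k)$.

Form a hypergraph with an edge for each placement that has distinct labels and differences. The edge consists of the piece, its labels and its differences, and its weight is its probability. Pair loads are $O_{R,\gamma}(1/n)$. Prescribe the class $P$ for the labels of special parents, and the ordinary class for all other labels and differences.

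By Lemma 5.3, each piece has load $1+o(1)$, and all other loads are less than 1. So Theorem 5.2 labels all but $\eta n$ of the bulk pieces, with distinct labels and differences. There are $O(n/R)$ pieces. Hence only $O(\tau n)$ labels in $P$, ordinary labels and ordinary differences remain unused.

### 9.3. Covering

Put $g=F/R_0$. There are $O(g)$ unused differences of times at most $F+g$. At least $Kg/(30\Delta)$ spine vertices of times $p\le0.1F$ have an unlabelled tooth, and they were determined before the classes were chosen. For each time $s\in[0.6F,F+g]$, at least $\nu/10$ of them are such that the opposite label of time $2s-p$ is in $X''$. As $1/K\ll\nu$, we can greedily use all these differences on teeth. The $O(g)$ new labels have times between $1.1F$ and $3F$.

Next we use the remaining differences $d=2k-s$ greater than $1.2k$. Here $g/2\le s\le0.8k$. An *option* for $d$ consists of a label $p$ at distance $i\in[s/8,s/4]$ from one end of $[-k,k]$, and the label $x$ at distance $s-i$ from the other end. Give the set $\{d,p,x\}$ weight $4\nu/s$, and prescribe $d\in D'$, $p\in P'$ and $x\in X'$.

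By Lemma 5.3, each such $d\in D'$ has load $1+o(1)$. Each $p\in P'$ has load $O(\nu)$. Each $x\in X'$ has load at most
$$\frac{4\nu\log(7/6)}{0.8\nu}+o(1)<1.$$
By Theorem 5.2, there are disjoint options for all but $\eta n$ of these differences. Whenever $p$ labels a special parent, give $x$ to its deleted leaf.

This leaves $O(\tau n)$ unused differences greater than $1.2k$. Each has $\Omega(\nu s)$ options with $p\in P''$ and $x\in X''$. The labels just given to teeth matter only if $s\ge F/20$, when they number only $O(s/R_0)$. As $\tau n$ is much smaller than $\nu g$, we can use all these differences greedily on deleted leaves.

Now label all remaining vertices other than the deleted leaves. They lie in $W$, in the top pieces and in the unlabelled bulk pieces, so there are at most $\nu^{\Delta+2}n$ of them. Given at most $\Delta$ labels and a parity, at least $\nu^{\Delta+1}k/100$ labels in $X''\cap[-k/10,k/10]$ have that parity and are joined to the given labels by distinct differences in $D'$. These differences are less than $1.2k$. So we can label the vertices greedily. We label $v^*$ last, choosing its parity so that the original labels of the vertices of even degree have an even sum.

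### 9.4. The last leaves

The labels of the parents of the unlabelled leaves, the unused labels and the unused differences form three multisets of equal size. They differ from $P$, $X$ and $D^+\cup D^-$ in $O(\nu n)$ elements.

An unused label $x$ with $|x|>0.4k$ has $\Omega(k)$ choices of $p\in P$ with $|x-p|\in D^+\cup D^-$. An unused difference in $(0.8k,1.2k]$ is used by $\Omega(k)$ edges between $P$ and $X$. Cover all such labels and differences greedily by leaves. The remaining elements lie in the ranges of Model II.

Give a minus sign to the remaining differences in $D^-$ and a plus sign to the others. Let $\Sigma$ be the sum of the parent labels, minus the sum of the unused labels, plus the sum of the signed differences. The $f_i$ are even, so $|\Sigma|=O(\nu k^2)$.

In the original labels, $\Sigma$ is congruent modulo 2 to $\sum_vd(v)f(v)+\binom n2$, however the remaining leaves are labelled. As $\sum_vf(v)=\binom n2$, this is congruent to the sum of the labels of the vertices of even degree. So $\Sigma$ is even.

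For each integer $s$ with $0<|s|\le k/10$, there are $\Omega(k)$ pairs $d\in D^+$, $d'\in D^-$ with $d-d'=s$. Reversing both signs lowers $\Sigma$ by $2s$. After $O(\nu k)$ such changes we have $\Sigma=0$.

Since $\nu\ll\kappa$, Lemma 6.2 in Model II now partitions the remaining elements into triples $(p,-x,\pm d)$. For each triple, give the label $x$ to a leaf whose parent has label $p$. Its edge uses $d$, and the labelling is graceful. ∎

## 10. Corollaries

**Proof of Corollary 1.4.** Let $c$ be as in Theorem 1.3 and take $C=\lceil2/c\rceil$. A spider with $\ell$ legs of average length at least $C$ has more than $C\ell$ vertices and at most $2\ell$ leaves. Subdividing each edge of a tree with $m\ge1$ edges at least $C$ times gives a tree with more than $Cm$ vertices and at most $2m$ leaves. In both cases Theorem 1.3 applies. ∎

We have not proved Conjecture 1.1 in full. Our results leave open the trees with more than $cn$ leaves whose order is not large in terms of their maximum degree.
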